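\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[A fully nonlinear flow for immersed $k$-convex hypersurfaces]{A fully nonlinear flow for immersed $k$-convex hypersurfaces in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed $n$-dimensional hypersurfaces in a Riemannian manifold which move with velocity $G = \big( \sum_{i_1<\dots<i_k} (\lambda_{i_1}+\dots+\lambda_{i_k}-k\kappa)^{-1} \big)^{-1}$. For $k=2$ and embedded hypersurfaces, Brendle and Huisken proved a convexity estimate and a pointwise curvature derivative estimate. We prove these estimates for all $2 \le k \leq n-1$, and without assuming embeddedness. The upper bound on $k$ is sharp. For embedded solutions, we also show that every tangent flow is a shrinking cylinder. The same results hold in Euclidean space for the flows by roots of the elementary symmetric polynomials $\sigma_2,\dots,\sigma_{n-1}$.

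The derivative estimate is proved first, by means of a Liouville theorem, and requires neither convexity nor noncollapsing. The convexity estimate then follows from a two-point maximum principle which is localized at the scales where the flow is cylindrical.
\end{abstract}
\maketitle

\section{Introduction}

Let $n \geq 3$, $2 \leq k \leq n-1$, and $\kappa \geq 0$, and let $X$ be a closed Riemannian manifold of dimension $n+1$. We call a hypersurface in $X$ with unit normal $\nu$ \emph{$\kappa$-$k$-convex} if its principal curvatures $\lambda_1 \leq \dots \leq \lambda_n$ satisfy $\lambda_1+\dots+\lambda_k > k\kappa$. We move such a hypersurface in the direction $-\nu$ with velocity
\begin{equation} \label{speed}
G = \Big( \sum_{i_1<\dots<i_k} \frac{1}{\lambda_{i_1}+\dots+\lambda_{i_k}-k\kappa} \Big)^{-1}.
\end{equation}
The curvature condition associated with this flow is
\begin{equation} \label{ambient}
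\sum_{i=1}^k \overline{R}(e_0,e_i,e_0,e_i) \geq -k\kappa^2 \quad \text{for all orthonormal } e_0,\dots,e_k.
\end{equation}
Brendle and Huisken \cite{BH} described the regions of high curvature when $k=2$ and the hypersurfaces are embedded. Our main result removes both restrictions.

\begin{theorem} \label{main}
Let $M_t$, $t \in [0,T)$, $T<\infty$, be a family of closed, immersed, $\kappa$-$k$-convex hypersurfaces in $X$ which move with velocity \eqref{speed}. Then: \\
(i) There is $\beta>0$ such that $G \geq \beta$ and $G \geq \beta H$. If \eqref{ambient} holds, then $T \leq \frac{k}{2} (\inf_{M_0} G)^{-2}$. \\
(ii) For each $m \geq 1$ there is a constant $C_m$ such that $|\nabla^m h| \leq C_m G^{m+1}$. \\
(iii) For each $\delta>0$ there is $K$ such that $\lambda_1 \geq -\delta G$ at all points where $G \geq K$. \\
(iv) For each $\delta>0$ there are $\eta>0$ and $K$ such that $\lambda_n-\lambda_k \leq \delta G$ at all points where $G \geq K$ and $\lambda_{k-1} \leq \eta G$. \\
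If the hypersurfaces $M_t = \partial \Omega_t$ are embedded, with outward normal $\nu$, then in addition: \\
(v) The inscribed radius is at least $\alpha/G$ for some $\alpha>0$. For each $\delta>0$ there is $K$ such that the outer radius is at least $1/(\delta G)$ at all points where $G \geq K$. \\
(vi) Let $p \in X$ be a limit of points at which $G \to \infty$. Every sequence of parabolic dilations about $(p,T)$ with factors tending to infinity has a subsequence which converges smoothly, with multiplicity one, to a shrinking cylinder $\R^m \times S^{n-m}$ with $0 \le m \leq k-1$. \\
The constants depend only on $T$, $k$, $\kappa$, $M_0$, $X$, and, where indicated, on $m$ or $\delta$.
\end{theorem}

Here the inscribed (outer) radius at a point is the radius of the largest geodesic ball in $\Omega_t$ (in its complement) which touches $M_t$ at that point.

The theorem fails for $k=n$. Indeed, take $\kappa=0$, so that $G=H$, and let $M_0$ be the product of a locally convex curve having a small loop with a flat torus. The curve develops a singularity modeled on the grim reaper \cite{Angenent}, and $H^{-2}|\nabla h|$ is unbounded on the grim reaper.

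Statement (i) is a routine extension of \cite{Andrews1} and \cite{BH}. For mean curvature flow, estimates of the types (ii)--(iv) are due to Huisken and Sinestrari \cite{HS1},\cite{HS2} and White \cite{White1},\cite{White2}; see also \cite{HK}. Convexity estimates for convex speeds were proved in \cite{ALM2}. For concave speeds, Langford and Lynch \cite{LL} obtained cylindrical estimates. These imply convexity when $k=2$, as in \cite{BH}, but not when $k \geq 3$. The closest earlier result for $k \geq 3$ is due to Lynch \cite{Lynch}. He proved a convexity estimate for the speeds $(\rho G^{-1}+(1-\rho)H^{-1})^{-1}$ with $\kappa=0$ and $\rho>0$ sufficiently small, and announced derivative estimates for embedded solutions of these flows (see also \cite{Lynch-thesis}). To our knowledge, (ii) and (iii) are new for the speed \eqref{speed} whenever $k \geq 3$, and (ii) is new for immersed hypersurfaces even when $k=2$. The inscribed radius estimate goes back to \cite{ALM1} and \cite{BH}; here it is a consequence of (ii). The outer radius estimate is the analogue of a theorem of Brendle \cite{Brendle} for mean curvature flow.

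We now describe the proof. In \cite{BH}, the derivative estimate is deduced from the convexity estimate and the structure of necks. We argue in the opposite order. If (ii) fails, a suitable blow-up produces a positive solution $f$ of a uniformly parabolic equation on an open subset of a flat spacetime, and $f$ tends to infinity at the boundary of that set. Strict concavity of the speed provides a bounded function $Q$ such that $\log f+Q$ is a \emph{sub}solution. We show that this forces $f$ to be constant, which leads to a contradiction (Section \ref{sec.derivative}).

The function $Q$ is an increasing function of $H/G$. Its supremum over a parabolic ball increases with the radius, and we use this in place of a monotonicity formula: over a long range of scales on which the supremum is almost constant, the flow is close to a shrinking cylinder (Section \ref{sec.cylinder}).

To prove (iii), we measure how deeply $\Omega_t$ penetrates a large exterior tangent ball. This depth is defined by a two-point function, in the spirit of \cite{Andrews2},\cite{AL},\cite{ALM1}. Unlike $\lambda_1$, it can be controlled by the maximum principle even where $M_t$ is far from convex. After multiplication by a weight, its maximum is forced to occur at a cylindrical scale, where the depth is zero (Section \ref{sec.convexity}). The weight combines the power $G^\sigma$ of Huisken \cite{Huisken} with a linear combination of $G$ and $H$, as in \cite{Lynch}.

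Finally, we reduce the immersed case to the embedded one by attaching to $M_t$ an inner collar whose depth does not depend on $t$ (Section \ref{sec.immersed}). The same construction extends the surgery theorem of \cite{BH} to immersions under the curvature condition \eqref{ambient}:

\begin{theorem} \label{filling}
If $X$ satisfies \eqref{ambient}, then every closed, immersed, $\kappa$-$k$-convex hypersurface $M_0$ in $X$ bounds a compact immersed manifold of dimension $n+1$. If $k=2$, each component of this manifold is a $1$-handlebody, and there is a flow with surgery which starts from $M_0$ and becomes extinct in finite time.
\end{theorem}

The idea of filling an immersed hypersurface by inward equidistants is due to Gromov \cite{Gromov}. Fillings in Euclidean space are also constructed in \cite{Gromov}, \cite{HS2}, and \cite{YZ}. We do not construct a flow with surgery for $k \geq 3$.

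Our arguments apply to a class of speeds $G = \gamma(h-\kappa g)$. Let $\Gamma_k$ be the cone of symmetric matrices with $\lambda_1+\dots+\lambda_k>0$. We use the following structure conditions.
\begin{itemize}
\item[(S1)] The domain of $\gamma$ is an open, convex, $O(n)$-invariant cone $\Gamma$ with $\Gamma_1 \subset \Gamma \subset \Gamma_{n-1}$. The function $\gamma$ is smooth, positive, $O(n)$-invariant, and homogeneous of degree one. It tends to zero at $\partial \Gamma$, and its derivative $\dot\gamma$ is positive definite.
\item[(S2)] $\ddot\gamma(A)[Y,Y]<0$ unless $Y \in \R A$.
\item[(S3)] For each compact set $\mathcal{K} \subset \Gamma$ there is $c>0$ such that
\[\mathcal{R}(A,B) := \gamma(B) - 2\gamma(A) + \dot\gamma(A)[AB^{-1}A] \geq c\,|A-B|^2\]
for all $A,B \in \mathcal{K}$ with $B$ positive definite.
\end{itemize}
For positive definite $A$, the inequality $\mathcal{R} \geq 0$ is the inverse-concavity which is used in \cite{AL}. Condition (S3) is stronger, since it is strict and allows $A$ to be indefinite. Sheng and Zhu \cite{SZ} have used a shifted form of the inequality $\mathcal{R} \ge 0$ to preserve an outer radius bound for certain perturbations of mean curvature flow.

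Let $E_m = \operatorname{diag}(0,\dots,0,1,\dots,1)$, with $m$ zeros. For a general cone $\Gamma$, we define $k$ as the least integer with $E_k \notin \Gamma$. (If $k=1$, the hypothesis on $\lambda_{k-1}$ in (iv) is void.)

\begin{theorem} \label{general}
Suppose that $\gamma$ satisfies (S1)--(S3), and that $\dot\gamma$ is bounded or $X$ is flat. Then the lower bounds for $G$ in Theorem \ref{main}(i), and statements (ii)--(vi), hold for closed hypersurfaces moving with velocity $G = \gamma(h-\kappa g)$. Condition (S3) is not needed for (ii), (vi), or the inscribed radius estimate.
\end{theorem}

\begin{corollary} \label{sigma}
Let $2 \leq l \leq n-1$. Statements (ii)--(vi) hold, with $k=n-l+1$, for closed hypersurfaces in $\R^{n+1}$ which move with velocity $\sigma_l^{1/l}$ and whose principal curvatures lie in the G\aa rding cone of $\sigma_l$.
\end{corollary}

\section{Basic properties} \label{sec.basic}

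Assume (S1) and (S2). Every $A \in \Gamma$ has rank at least two and satisfies $|A| \leq C \tr A$, $\gamma(A) \leq C \tr A$, and $\dot\gamma(A)[A] = \gamma(A)$. For $A,B \in \Gamma$ we put
\[\mathcal{D}(A,B) = \dot\gamma(A)[B]-\gamma(B).\]
By (S2) and Taylor's formula, $c \dist(B,\R A)^2 \leq \mathcal{D}(A,B) \leq C|B-A|^2$ on compact subsets of $\Gamma$. If $B>0$ and $Y=B-A$, then $AB^{-1}A = A-Y+YB^{-1}Y$, and hence
\begin{equation} \label{RD}
\mathcal{R}(A,B) = \dot\gamma(A)[YB^{-1}Y]-\mathcal{D}(A,B).
\end{equation}

\begin{proposition} \label{harmonic}
For $2 \leq k \leq n-1$, the function $\gamma = (\sum_{|I|=k} \lambda_I^{-1})^{-1}$ on $\Gamma_k$, where $\lambda_I = \sum_{i \in I} \lambda_i$, satisfies (S1)--(S3), and $\dot\gamma$ is bounded.
\end{proposition}

\textbf{Proof.}
Let $\iota_i$ denote interior multiplication by $e_i$, and define $J: \Lambda^k \R^n \to \R^n \otimes \Lambda^{k-1}\R^n$ by $J = \sum_i e_i \otimes \iota_i$. We let symmetric matrices act on the factor $\R^n$ and write $\mathbf{A} = J^*AJ$. The eigenvalues of $\mathbf{A}$ are the numbers $\lambda_I$, so $\gamma(A) = (\tr \mathbf{A}^{-1})^{-1}$. If $A$ is diagonal, then
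\begin{equation} \label{first.derivative}
\dot\gamma(A)[Y] = \gamma^2 \tr(\mathbf{A}^{-1}\mathbf{Y}\mathbf{A}^{-1}) = \sum_{|I|=k} \frac{\gamma^2}{\lambda_I^2} \sum_{i \in I} Y_{ii}.
\end{equation}
Since $\sum_I \gamma/\lambda_I = 1$, we obtain (S1) and $\tr \dot\gamma \leq k$. Next,
\[\ddot\gamma(A)[Y,Y] = -2\gamma^3 \big( |\mathbf{A}^{-\frac12}|^2 \, |\mathbf{A}^{-\frac12}\mathbf{Y}\mathbf{A}^{-1}|^2 - \langle \mathbf{A}^{-\frac12},\mathbf{A}^{-\frac12}\mathbf{Y}\mathbf{A}^{-1} \rangle^2 \big).\]
This is negative unless $\mathbf{Y} \in \R\mathbf{A}$. The map $Y \mapsto \mathbf{Y}$ is injective because $k \leq n-1$, so (S2) holds.

To prove (S3), put $\Pi(A) = \gamma(A) AJ\mathbf{A}^{-1}$. Expanding the square gives
\[\mathcal{R}(A,B) = |B^{-\frac12}(\Pi(A)-\Pi(B))|^2.\]
It therefore suffices to show that $|A-B| \leq C\Delta$ on compact subsets of $\Gamma_k$, where $\Delta = |\Pi(A)-\Pi(B)|$. Since $J^*\Pi(A) = \gamma(A) \operatorname{id}$, we have $|\gamma(A)-\gamma(B)| \leq C\Delta$. Moreover, $BJ = \gamma(B)^{-1}\Pi(B)\mathbf{B}$ lies within distance $C\Delta$ of the linear space $\mathcal{V}_A = \{AJS: S \in \operatorname{End}(\Lambda^k \R^n)\}$. This space depends continuously on $A$, because $AJ$ is injective.

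We claim that $YJ \in \mathcal{V}_A$ only if $Y \in \R A$. We may assume that $A$ is diagonal. Then $YJ=AJS$ means that $\sum_j Y_{ij}\iota_j = \lambda_i \iota_i S$ for each $i$. Applying $\iota_i$ gives $\sum_{j \neq i} Y_{ij} \iota_i\iota_j = 0$ on $\Lambda^k \R^n$. Since $k \geq 2$, the matrix $Y$ is diagonal. Hence $\lambda_j Y_{ii} \iota_j \iota_i = \lambda_i\lambda_j \iota_j\iota_i S = \lambda_i Y_{jj} \iota_j\iota_i$, and the claim follows.

By compactness, the claim implies $\dist(B,\R A) \leq C\Delta$. Together with $|\gamma(A)-\gamma(B)| \leq C\Delta$, this gives $|A-B| \leq C\Delta$. \\

\begin{proposition} \label{roots}
For $2 \leq l \leq n-1$, the function $\gamma = \sigma_l^{1/l}$ on the G\aa rding cone satisfies (S1)--(S3).
\end{proposition}

\textbf{Proof.}
Condition (S1) is classical \cite{Garding}. By hyperbolicity, $\sigma_l(A+sY) = \sigma_l(A) \prod_i (1+s\mu_i)$ with real numbers $\mu_i$, and $-\ddot\gamma(A)[Y,Y]/\gamma(A)$ is the variance of these numbers. If they all equal $\mu$, then $\Gamma$ contains $A+s(Y-\mu A)$ for every $s$. As $\Gamma$ contains no line, $Y=\mu A$. This proves (S2).

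Let $Z = AB^{-1}A$ and $Y=B-A$. The Cauchy-Schwarz inequality on $\Lambda^l \R^n$ gives $\sigma_l(Z)\sigma_l(B) \geq \sigma_l(A)^2$. Hence $Z \in \Gamma$ and
\[\mathcal{R}(A,B) = \mathcal{D}(A,Z)+\gamma(Z)+\gamma(B)-2\gamma(A) \geq \mathcal{D}(A,Z) + \big( \gamma(Z)^{\frac12}-\gamma(B)^{\frac12} \big)^2.\]
Suppose that $Y \neq 0$ and $\mathcal{R}=o(|Y|^2)$ along a sequence in a compact set. By \eqref{RD}, $YB^{-1}Y = O(|Y|^2)$. Thus $Z = A-Y+O(|Y|^2)$ stays in a compact subset of $\Gamma$, and we obtain $Z = sA+o(|Y|)$ for some numbers $s$, as well as $\gamma(Z)=\gamma(B)+o(|Y|)$. If $Y \to 0$, these relations say that $Y = (1-s)A+o(|Y|)$ and $\dot\gamma(A)[Y]=o(|Y|)$, which is impossible. Otherwise we pass to a limit with $Y \neq 0$, $\gamma(Z)=\gamma(B)=\gamma(A)$, and $Z=A$. Then $Y = \lim YB^{-1}Y \geq 0$, which contradicts $\gamma(B)=\gamma(A)$. \\

Condition (S3) will be used only through the following lemma.

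\begin{lemma} \label{shift}
Assume (S1)--(S3). Given $\beta,K>0$, there is $\tau>0$ with the following property. Let $A \in \Gamma$ and $B \in \Gamma \cup \{0\}$ satisfy $\beta \tr A \leq \gamma(A)=1$, $\beta \tr B \leq \gamma(B) \leq K$, and $B>-\tau I$. Then
\[\mathcal{D}(A,B) \leq \dot\gamma(A)[Y(B+\tau I)^{-1}Y], \qquad Y=B-A.\]
\end{lemma}

\textbf{Proof.}
If $|B| \leq b$ and $\tau \leq b$ for a small number $b$, the left side is at most $Cb$ and the right side is at least $c/b$. We may therefore assume that $A$ and $B$ lie in a compact convex subset of $\Gamma$. By (S3) and \eqref{RD}, applied to $A+\tau I$ and $B+\tau I$,
\[\dot\gamma(A+\tau I)[Y(B+\tau I)^{-1}Y] \geq \mathcal{D}(A+\tau I,B+\tau I)+c|Y|^2.\]
By Taylor's formula, $\mathcal{D}(A+\tau I,B+\tau I) \geq \mathcal{D}(A,B)-C\tau|Y|^2$. Moreover, $\dot\gamma(A) \geq (1-C\tau)\dot\gamma(A+\tau I)$ and $\mathcal{D}(A,B) \leq C|Y|^2$. The assertion follows if $\tau$ is small. \\

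Now let $M_t$ be a closed immersed solution with velocity $G=\gamma(h-\kappa g)$. We write
\[a = \dot\gamma(h-\kappa g), \qquad \Box = \partial_t - a^{ij}\nabla_i\nabla_j, \qquad V = a^{ij}h_{ip}h_{jp}.\]
The standard evolution equations, Simons' identity, and the inequality $a^{ij}h_{ij} \geq G$ give (cf. \cite{Andrews1},\cite{BH})
\begin{align}
\Box G &= (V+a^{ij}\overline{R}_{i\nu j\nu}) \, G, \label{evol.G} \\
\Box H &\leq VH+\sum_p \ddot\gamma[\nabla_p h,\nabla_p h] + C(1+|a|)(H+1). \label{evol.H}
\end{align}
The last term is absent if $X$ is flat. If $\dot\gamma$ is bounded or $X$ is flat, the maximum principle, applied first to $G$ and then to $H/G$, yields $\beta>0$ such that
\begin{equation} \label{pinching}
G \geq \beta \quad \text{and} \quad G \geq \beta H \quad \text{on } [0,T).
\end{equation}
For the speed \eqref{speed}, we have $V = \dot\gamma[(h-\kappa g)^2]+2\kappa G+\kappa^2 \tr a \geq G^2/k+\kappa^2 \tr a$. By \eqref{first.derivative}, condition \eqref{ambient} implies $a^{ij}\overline{R}_{i\nu j\nu}+\kappa^2\tr a \geq 0$. In that case $\Box G \geq G^3/k$. This proves Theorem \ref{main}(i).

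From now on we assume only (S1), (S2), and \eqref{pinching}; condition (S3) is added in Section \ref{sec.convexity}. Positive constants $c$ and $C$ may depend on the solution. By \eqref{pinching}, $(h-\kappa g)/G$ lies in a compact subset of $\Gamma$. In particular, $a$ is uniformly elliptic, $|h|$ and $H$ are comparable to $G$, and $V$ is comparable to $G^2$. The first inequality in the next lemma is the gradient inequality of \cite{BH}.

\begin{lemma} \label{Q}
We have
\begin{equation} \label{good.term}
\Box H \leq VH-c\,G^{-1}|\nabla h|^2+CG.
\end{equation}
Moreover, there is a bounded function $Q$, which is a strictly increasing function of $H/G$, such that
\begin{equation} \label{evol.Q}
\Box Q \leq -G^{-2}|\nabla h|^2+C.
\end{equation}
\end{lemma}

\textbf{Proof.}
Let $S$ be a totally symmetric three-tensor and $A \in \Gamma$. By (S2), $\sum_p \ddot\gamma(A)[S_p,S_p]$ vanishes only if $S_{pij}=s_pA_{ij}$ for some vector $s$. Since $A$ has rank at least two, this forces $S=0$. By the Codazzi equations, $\nabla h$ is totally symmetric up to a bounded term. Hence \eqref{good.term} follows from \eqref{evol.H} by compactness. The function $q=H/G$ therefore satisfies
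\[\Box q \leq 2\langle a\nabla \log G,\nabla q \rangle-c\,G^{-2}|\nabla h|^2+C.\]
Consequently, $\Box e^{Nq} \leq Ne^{Nq}\big((C/N-c)G^{-2}|\nabla h|^2+C\big)$. We take $N$ large, and let $Q$ be a suitable multiple of $e^{Nq}$. \\

\begin{definition}
Let $p_j \in X$, let $t_j \leq T$ with $t_j \to T$, and let $r_j \to 0$. The associated \emph{blow-up sequence} is obtained by multiplying the metric of $X$ by $r_j^{-2}$, replacing $t$ by $r_j^{-2}(t-t_j)$, and discarding positive times. We use normal coordinates at $p_j$.
\end{definition}

Along a blow-up sequence, the ambient metrics converge to the Euclidean metric, $\kappa$ becomes $r_j\kappa$, and the constant $C$ in \eqref{evol.Q} becomes $Cr_j^2$.

\emph{In Sections \ref{sec.derivative}--\ref{sec.convexity}, we assume that $M_t=\partial\Omega_t$ is embedded.} Since $G>0$, the domains $\Omega_t$ decrease, and each point of $X$ lies on at most one of the hypersurfaces $M_t$.

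\section{The pointwise curvature derivative estimate} \label{sec.derivative}

We begin with the Liouville theorem.

\begin{lemma} \label{liouville}
Let $U \subset \R^n \times (-\infty,0]$ be relatively open, with $(0,0) \in U$, and let $\Box = \partial_t-a^{ij}\partial_i\partial_j$ be uniformly parabolic on $U$. Suppose that $f>0$ is smooth, that $\Box f=0$, and that $f \to \infty$ at each point of the relative boundary of $U$. Suppose further that $\Box(\log f+Q) \leq 0$ for some bounded smooth function $Q$ on $U$. Then $U=\R^n \times (-\infty,0]$ and $f$ is constant.
\end{lemma}

\textbf{Proof.}
Outside $U$, we put $a^{ij}=\delta^{ij}$ and $f=\infty$. We may assume $f(0,0)=1$. If $\chi$ is smooth, concave, nondecreasing, and eventually constant, then $\chi(f)$ is a smooth supersolution on the whole half-space. We let $\chi$ increase to the identity. The weak Harnack inequality (Theorem \ref{KS}(a)) then gives
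\begin{equation} \label{Lp}
\|f\|_{L^p(B_2 \times [-3,-\frac12])} \leq C
\end{equation}
for some $p>0$. In particular, $U$ is dense in this cylinder.

Let $\psi$ be a smooth convex function with $\psi(s)=0$ for $s \leq 0$ and $\psi(s)=s-1$ for $s \geq 2$. For $\varepsilon>0$, the function $\psi(\log f+Q-\varepsilon f)$ vanishes near the boundary of $U$, so it extends by zero to a smooth subsolution. By \eqref{Lp}, its $L^p$-norm is bounded independently of $\varepsilon$. We apply the local maximum principle (Theorem \ref{KS}(b)) and let $\varepsilon \to 0$. It follows that $f \leq C$ on $U \cap (B_1 \times [-2,-\frac12])$. Since $U$ is dense there and $f$ blows up at its boundary, $U$ contains the whole cylinder $B_1 \times [-2,-\frac12]$.

The hypotheses are invariant under translations, parabolic dilations, and multiplication of $f$ by constants. We have thus shown that $f(y,t-r^2) \leq Cf(x,t)$ whenever $(x,t) \in U$ and $|y-x| \leq r$. We iterate this $\lceil 1+|y|^2/s \rceil$ times along the segment from $(0,0)$ to $(y,-s)$. It follows that $U$ contains all points with negative time, and that $v=\log f+Q$ satisfies
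\[v(y,-s) \leq C(1+|y|^2/s) \qquad \text{for all } s>0.\]
On each strip $\R^n \times [-s,-s']$ with $s'>0$, the subsolution $v$ is bounded above by a quadratic function. We may therefore compare it with the supersolution $C(1+(|y|^2+K(t+s))/s)$, where $K=2\sup \tr a$. Letting $s \to \infty$ shows that $v$ is bounded from above. Hence $f$ is bounded, and $U$ is the whole half-space. By Theorem \ref{KS}(c), $f$ is constant. \\

The next lemma ensures that our blow-up limit has a single sheet. It is a form of the one-sided minimization property of \cite{White1}.

\begin{lemma} \label{one.sheet}
Consider a blow-up sequence, a time $s \leq 0$, and a ball $\mathcal{B} \subset \R^n$. Suppose that $M_s$ contains two graphs over $\mathcal{B}$, with $\nu$ pointing upward on both, which converge smoothly to $\mathcal{B} \times \{0\}$. Then the two graphs coincide for large $j$.
\end{lemma}

\textbf{Proof.}
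If not, they are disjoint, since $M_s$ is embedded. After shrinking $\mathcal{B}$ slightly, we may assume that $M_s$ is transversal to $\partial \mathcal{B} \times \R$. Let $E$ be the set of points between the two graphs which do not lie in $\overline{\Omega}_s$. Since $t_j \to T$, the set $E$ lies in the region foliated by the hypersurfaces $M_t$, $t<s$. The unit normal $\nu$ of this foliation satisfies $\operatorname{div} \nu=H>0$. On $\partial E \cap M_s$, the outward normal of $E$ is $-\nu$. The divergence theorem shows that the area of $\partial E \cap M_s$ is at most the area of the lateral boundary of $E$, which tends to zero. But $\partial E \cap M_s$ contains the lower graph. This is a contradiction. \\

\begin{theorem} \label{derivative}
For each $m \geq 1$, we have $|\nabla^m h| \leq C_m G^{m+1}$.
\end{theorem}

\textbf{Proof.}
It suffices to bound $\Lambda = \max\{G^{-2}|\nabla h|,(G^{-3}|\nabla^2 h|)^{1/2}\}$, since the remaining estimates then follow from Schauder theory at the scale $G^{-1}$. Suppose that $\Lambda$ is unbounded. We choose points $(x_j,t_j)$ such that
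\[\Lambda_j := \Lambda(x_j,t_j) = \max_{t \leq t_j} \max_{M_t} \Lambda \to \infty.\]
Consider the blow-up sequence at these points with $r_j=(\Lambda_j G(x_j,t_j))^{-1}$, in coordinates in which $\nu(0,0)=e_{n+1}$. On the rescaled flows, put
\[b_j=\Lambda_j(h-r_j\kappa g), \qquad f_j=\Lambda_j G=\gamma(b_j).\]
Then $f_j(0,0)=1$ and
\begin{equation} \label{normalization}
|\nabla b_j| \leq f_j^2, \qquad |\nabla^2 b_j| \leq f_j^3,
\end{equation}
with equality in one of these at $(0,0)$. By \eqref{evol.G}, $|\nabla f_j^{-1}|+|\partial_t f_j^{-2}| \leq C$. Thus $f_j$ changes by at most a factor of two on the intrinsic parabolic neighborhood of radius $c/f_j$ of any point. This neighborhood extends both backward and forward in time, within $\{t \leq 0\}$. We call it a sheet.

Consider a bounded sequence of points at which $f_j$ has a positive limit. On the corresponding sheets, $h$, $G$, and $\nabla G$ tend to zero, so a subsequence of the sheets converges to a static flat disk. The functions $b_j$, $f_j$, and $Q$ converge smoothly along a subsequence, by \eqref{normalization} and Schauder estimates. Since $\Lambda_j r_j \leq 1/\beta$, the ambient curvature terms in the evolution equation and the Codazzi equation for $b_j$ tend to zero.

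We pass to a subsequence along which the sets
\[\{(y,t,\nu(y,t),f_j(y,t)): y \in M_t\} \subset \R^{n+1} \times (-\infty,0] \times S^n \times (0,\infty)\]
converge in the sense of Kuratowski to a set $\mathcal{S}$. Let $U$ be the set of all $(y',t) \in \R^n \times (-\infty,0]$ such that $((y',0),t,e_{n+1},\varrho) \in \mathcal{S}$ for some $\varrho$. By Lemma \ref{one.sheet}, the sheets associated with points of $U$ agree on their overlaps for large $j$. Hence $\varrho$ is unique, and we denote it by $f(y',t)$. The set $U$ contains a parabolic neighborhood of radius $c/f$ of each of its points. It is therefore relatively open, and $f \to \infty$ at its relative boundary.

Along a diagonal subsequence, we obtain smooth limits $b$, $f=\gamma(b)$, and $Q$ on $U$. With $a=\dot\gamma(b)$, \eqref{evol.G} and \eqref{evol.Q} become
\[\Box f=0, \qquad \Box Q \leq -f^{-2}|\nabla b|^2.\]
Since $\Box \log f = f^{-2}\langle a\nabla f,\nabla f \rangle \leq Cf^{-2}|\nabla b|^2$, the function $\log f+CQ$ is a subsolution. By Lemma \ref{liouville}, $U$ is the whole half-space and $f \equiv 1$.

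At time $0$, the Codazzi equations give $b=D^2u$ for a smooth function $u$ on $\R^n$. This function satisfies $\gamma(D^2u)=1$, and $D^2u$ takes values in a compact subset of $\Gamma$. By Theorem \ref{EK}, $b(\cdot,0)$ is constant. This contradicts the equality in \eqref{normalization} at $(0,0)$. \\

Theorem \ref{derivative} implies $|\nabla G^{-1}|+|\partial_t G^{-2}| \leq C$. From now on, the \emph{sheet} through a point means its intrinsic parabolic neighborhood of radius $c/G$. On it, $G$ changes by at most a factor of two, and all derivatives of $h$ satisfy scale-invariant bounds.

\section{The inscribed radius estimate}

\begin{proposition} \label{inscribed}
The inscribed radius is at least $\alpha/G$ for some constant $\alpha>0$.
\end{proposition}

\textbf{Proof.}
Fix $x \in M_t$, and put $G_0=G(x,t)$ and $\rho=c/G_0$ with $c$ small. In normal coordinates at $x$, the sheet through $x$ contains a graph $y_{n+1}=\varphi(y')$ over $\{|y'|<2\rho\}$, with upward normal $\nu$ and $H \geq G_0/C$. Let $\Sigma_s$ be the graph of $\varphi-sG_0(\rho^2-|y'|^2)$ over $\{|y'| \leq \rho\}$. For $0 \leq s \leq s_0$, where $s_0$ is a uniform constant, $\Sigma_s$ has positive mean curvature with respect to the upward normal.

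For small $s>0$, the open lens between $\Sigma_s$ and $\Sigma_0$ lies in $\Omega_t$. If this fails for some $s \leq s_0$, then at a first value of $s$ the hypersurface $M_t$ touches $\Sigma_s$ from below at an interior point. There $\nu$ points downward, so $H<0$, which is impossible. Hence the lens between $\Sigma_{s_0}$ and $\Sigma_0$ lies in $\Omega_t$. It contains a ball of radius $\alpha/G_0$ which touches $M_t$ at $x$. \\

\section{The cylindrical estimate and tangent flows} \label{sec.cylinder}

Fix an isometric embedding of $X$ into a Euclidean space. Given a blow-up sequence, we denote by $|y|$ the rescaled Euclidean distance from $y$ to $p_j$, and we define
\[\omega = |y|^2-t+G^{-2}\]
on the rescaled flows. The function $|y|^2$ has bounded Hessian on the ambient manifold. Theorem \ref{derivative} therefore gives
\begin{equation} \label{omega}
|\Box\omega| \leq C, \qquad |\nabla\omega|^2 \leq C\omega.
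\end{equation}
By \eqref{evol.G}, there is $c_0>0$ such that, for each $R$ and all sufficiently large $j$,
\begin{equation} \label{radius}
\Box G^{-2} \leq -c_0 \quad \text{on } \{\omega \leq R\}.
\end{equation}
The constants $C$ and $c_0$ are independent of the blow-up sequence. We call a sequence of points $z_j$ on the rescaled flows \emph{maximal} if $\omega(z_j)$ is bounded and
\[\limsup_{j \to \infty} \Big( \sup_{\{\omega \leq R\}} Q-Q(z_j) \Big) \leq 0 \qquad \text{for every } R.\]
We say that the flows \emph{converge to a cylinder} on a time interval if, on compact subsets of spacetime, the hypersurfaces converge smoothly and with multiplicity one to a shrinking cylinder $\R^m \times S^{n-m}$ with $m \leq k-1$, and the domains converge to the solid cylinders.

\begin{lemma} \label{rigidity}
Suppose that the points $z_j$ are maximal and lie at a fixed time $t_*$, and that $G(z_j)$ is bounded. Then a subsequence of the flows converges to a cylinder on $(-\infty,t_*]$.
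\end{lemma}

\textbf{Proof.}
A subsequence of the sheets through $z_j$ converges smoothly to a flow in $\R^{n+1}$ on which $Q$ attains its maximum at the limit of $z_j$. By \eqref{evol.Q} and the strong maximum principle, $Q$ is constant and $\nabla h=0$ on the part of this flow with $t \leq t_*$. This part is therefore a piece of a shrinking cylinder $\R^m \times S^{n-m}$. Since $E_m \in \Gamma$, we have $m \leq k-1 \leq n-2$.

At each point of this piece, $Q$ is again maximal and $0<G \leq \lim G(z_j)$. We may thus repeat the argument there, on a sheet whose size is bounded from below. In this way we obtain parts $M_t'$ of $M_t$ which converge to the entire shrinking cylinder for $t \leq t_*$. The cylinder is simply connected, so these parts are graphs over larger and larger compact subsets of it.

It remains to exclude other parts of $M_t$. Within any fixed ball, and for large $j$, the region outside $M_{t_*}'$ is swept out by the hypersurfaces $M_t'$ with $t<t_*$. It therefore contains no other points of the flow. Write points of $\R^{n+1}$ as $(y',y'')$, where $y' \in \R^m$ is the coordinate along the axis. Let $K$ be the set of points strictly inside $M_{t_*}'$ which do not belong to $\Omega_{t_*}$, and suppose that $K$ meets a fixed ball for infinitely many $j$. For small $\varepsilon>0$, the Hessian of $\phi=|y''|^2-\varepsilon|y'|^2$ has positive trace on every $n$-plane. If $R$ is large, the maximum of $\phi$ on $K \cap \{|y'| \leq R\}$ is attained at a point with $|y'|<R$. This cannot be an interior point of $K$. Hence it lies on $M_{t_*}$, and $\partial_\nu\phi \leq 0$ there, because $\nu$ points into $K$. This gives
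\[0 \geq \Delta_{M_{t_*}}\phi = \tr_{TM_{t_*}} \overline{\nabla}^2\phi-H\partial_\nu\phi>0,\]
a contradiction. \\

As a first consequence, we recover the cylindrical estimate of \cite{BH} and \cite{LL}.

\begin{corollary} \label{cylindrical}
Let $q_m=(n-m)/\gamma(E_m)$. For each $\delta>0$, we have $H \leq (q_{k-1}+\delta)G$ wherever $G$ is sufficiently large. Moreover, if $m \le k-1$ and $A \in \Gamma$ annihilates $e_1,\dots,e_m$, then $\tr A \geq q_m\gamma(A)$, with equality only if $A \in \R E_m$.
\end{corollary}

\textbf{Proof.}
By symmetry, $\dot\gamma(E_m)[A]=\tr A/q_m$ for such a matrix $A$. The second assertion thus follows from the lower bound for $\mathcal{D}(E_m,A)$. In particular, $q_0<\dots<q_{k-1}$. To prove the first assertion, choose points with $G \to \infty$ along which $H/G$ tends to the largest possible limit, and rescale so that $G=1$ at these points. They form a maximal sequence. By Lemma \ref{rigidity}, the limit of $H/G$ equals $q_m$ for some $m \leq k-1$. \\

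The next result is our substitute for the monotonicity formula. It allows the curvature at the points $z_j$ to tend to infinity.

\begin{proposition} \label{blowdown}
Suppose that the points $z_j$ are maximal and $\omega(z_j) \to 0$. Then a subsequence of the flows converges to a cylinder on $(-\infty,0)$. At time $0$, this cylinder collapses onto a linear subspace.
\end{proposition}

\textbf{Proof.}
By \eqref{omega}, there is $K$ such that $\Box\big(e^{K(t+1)}(1+\omega)^2\big) \geq 0$. For $-1 \le t \le 0$, let
\[\Psi = G^{-2}+\frac{c_0}{2}\,t-\varepsilon e^{K(t+1)}(1+\omega)^2, \qquad \varepsilon=\frac{c_0}{4}\,e^{-K}.\]
Then $\Psi \leq C-\frac{\varepsilon}{2}\omega^2$ and $\Psi(z_j) \to -c_0/4$. By \eqref{radius}, $\Box\Psi \leq -c_0/2$ on $\{\omega \leq R\}$ for large $j$.

Fix $\eta>0$, and let $z_j'$ be a maximum point of $Q+\eta\Psi$ among all times between $-1$ and the time of $z_j$. Since $Q$ is bounded, $\omega(z_j') \leq C(\eta)$. For large $j$, we thus have $\Box(Q+\eta\Psi) \leq Cr_j^2-\eta c_0/2<0$ at $z_j'$. Hence $z_j'$ lies at time $-1$. Maximality of $z_j$ gives $Q(z_j') \leq Q(z_j)+o(1)$, and consequently $\Psi(z_j') \geq -c_0/4-o(1)$. It follows that, for large $j$,
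\[G(z_j')^{-2} \geq \frac{c_0}{8}, \qquad \omega(z_j') \leq C, \qquad Q(z_j') \geq Q(z_j)-C\eta,\]
where $C$ is independent of $\eta$. If we let $\eta \to 0$ sufficiently slowly, the points $z_j'$ satisfy the hypotheses of Lemma \ref{rigidity}. Hence a subsequence converges to a cylinder on $(-\infty,-1]$.

By scaling, the same holds on $(-\infty,-s]$ for each $s>0$, and at time $-s$ the cylinder contains a point with $\omega \leq Cs$. A diagonal argument completes the proof. \\

\textbf{Proof of statement (vi).}
Define $\omega$ on the original flow, with center $(p,T)$. The sets $\{\omega \leq r^2\}$ are nonempty for all $r>0$. The function $\Theta(r)=\sup_{\{\omega \leq r^2\}} Q$ is bounded and monotone, so it has a limit as $r \to 0$. Given $r_j \to 0$, choose $z_j$ with $\omega(z_j) \leq r_j^4$ and $Q(z_j) \geq \Theta(r_j^2)-1/j$. In the blow-up sequence with scales $r_j$, these points satisfy the hypotheses of Proposition \ref{blowdown}. \\

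\section{The convexity estimate} \label{sec.convexity}

In this section we also assume (S3). For $\varepsilon>0$, let
\[\mu=\varepsilon\,(2\beta^{-1}G-H), \qquad \xi=\nabla\log\mu.\]
By \eqref{pinching}, $\varepsilon G/\beta \leq \mu \leq 2\varepsilon G/\beta$. By \eqref{evol.G}, \eqref{good.term}, and Theorem \ref{derivative},
\begin{equation} \label{evol.mu}
\Box\mu \geq (V+c_1|\xi|^2-C)\,\mu, \qquad |\xi| \leq CG,
\end{equation}
where $c_1$ and $C$ are independent of $\varepsilon$. We fix $\sigma \in (0,1)$ such that $\sigma a \leq c_1 I$. For $x \in M_t$ and $y \in X$ with $d(x,y) \leq \frac12 \operatorname{inj}(X)$, we put $w=\exp_x^{-1}(y)$ and define
\[Z(x,y,t)=\langle w,\nu(x,t) \rangle-\frac{\mu(x,t)}{2}\,|w|^2, \qquad D(x,t)=\max_{y \in \overline{\Omega}_t} Z(x,y,t).\]
The function $D$ is upper semicontinuous, and $0 \leq D \leq 1/(2\mu)$. In Euclidean space, $D$ vanishes exactly when the exterior tangent ball of radius $1/\mu$ is disjoint from $\Omega_t$.

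\begin{lemma} \label{two.point}
There are $\varepsilon_0,\eta_0>0$ such that the following holds for each $\varepsilon \leq \varepsilon_0$. Consider a blow-up sequence and points $z_j$ with $G(z_j)=1$ and $\liminf D(z_j)>0$. Let $\phi_j$ be smooth functions such that $D \leq \mu^{1+\sigma}e^{\phi_j}$ on a backward parabolic neighborhood of $z_j$, with equality at $z_j$. Then $|\nabla\phi_j|^2+|\Box\phi_j| \geq \eta_0$ at $z_j$ for all large $j$.
\end{lemma}

\textbf{Proof.}
Suppose that the conclusion fails along a subsequence. We drop the index $j$, write $z_j=(x,t)$ and $d=\mu^{1+\sigma}e^\phi$, and let $y$ be a point at which the maximum defining $D(x,t)$ is attained. Then $|w| \leq 2/\mu$ is bounded independently of $j$. The function $Z$ converges smoothly to its Euclidean counterpart. The terms coming from the ambient curvature, from $\kappa$, and from the constant $C$ in the first inequality of \eqref{evol.mu} all tend to zero, while $d$ stays bounded away from zero. We therefore omit these terms and compute in $\R^{n+1}$, passing to a subsequence along which the quantities in the computation converge. The only such quantity which is not bounded in advance is the curvature at $y$, and it is bounded in Step 2. In this proof, all constants are independent of $\varepsilon$. We write $A=h(x,t)$ and $A'=A+\mu I$.

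\textit{Step 1: A bound for $d$.} By \eqref{evol.mu} and the choice of $\sigma$,
\begin{align*}
\frac{\Box d}{d} &= (1+\sigma)\Big( \frac{\Box\mu}{\mu}-\sigma\langle a\xi,\xi \rangle \Big)+\Box\phi-2(1+\sigma)\langle a\xi,\nabla\phi \rangle-\langle a\nabla\phi,\nabla\phi \rangle \\
&\geq (1+\sigma)V-C\eta_0^{1/2}.
\end{align*}
If $\eta_0$ is small, we obtain $\Box d-Vd \geq c_2d$ for some $c_2>0$.

The point $y$ belongs to $\overline{\Omega}_{t'}$ for all $t' \leq t$. Holding $y$ fixed, we thus have $\Box d \leq \Box Z$. The identities $\Box x=0$, $\Box\nu=V\nu$, and $\tr(aA)=1$ give
\[\Box Z = VZ+2+\mu\tr a-2\mu\langle a\xi,w^\top \rangle-\tfrac12|w|^2(\Box\mu-V\mu).\]
Hence
\begin{equation} \label{crude}
c_2d \leq \mathcal{T} := 2+\mu\tr a-2\mu\langle a\xi,w^\top \rangle-\frac{c_1}{2}\mu|w|^2|\xi|^2.
\end{equation}
By Young's inequality, $\mathcal{T} \leq C$. Thus $d \leq C$, and $\delta := \mu d$ satisfies $\delta \leq C\varepsilon$.

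\textit{Step 2: Variation of $y$.} The gradient of $Z$ in $y$ is $\nu-\mu w$. It has length $\zeta=(1-2\delta)^{1/2}$, which is close to $1$. Hence $y \in M_t$ and
\[\nu-\mu w=\zeta\,\nu(y).\]
Put $B=\zeta h(y)$. The Hessian of $Z$ in $y$ along $M_t$ is $-(B+\mu I)$, so $B \geq -\mu I$. The normal motion of $y$ contributes $-\gamma(B)$ to $\partial_tZ$. Given a linear map $P:T_xM_t \to T_yM_t$, we let $y$ depend on $x$ with differential $P$. In place of \eqref{crude}, we obtain
\begin{equation} \label{fine}
c_2d \leq \mathcal{T}-\gamma(B)-2a^{ij}\langle A'e_i-\mu\xi_iw,Pe_j \rangle+\tr\big(aP^*(B+\mu I)P\big).
\end{equation}
The choice $P=0$ shows that $\gamma(B) \leq C$. We can therefore fix $\tau$ as in Lemma \ref{shift}, and choose $\varepsilon_0$ so small that $\mu \leq \tau/2$.

\textit{Step 3: Two choices of $P$.} Write $\nu(y)=\cos\theta\,\nu-\sin\theta\,e$, where $e \in T_xM_t$ is a unit vector and $\theta \in [0,\pi]$. Then
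\[\mu w^\top=\zeta\sin\theta\,e, \qquad \mu^2|w|^2=2\zeta(1-\cos\theta)+(1-\zeta)^2.\]
The first order condition in $x$ reads $A'w^\top-\frac12\mu|w|^2\xi=d((1+\sigma)\xi+\nabla\phi)$. Multiplying it by $\mu$ gives
\begin{equation} \label{first.order}
\sin\theta\,A'e=(1-\cos\theta)\,\xi+O(\delta).
\end{equation}
Let $O_\pm:T_xM_t \to T_yM_t$ be the two isometries which fix the orthogonal complement of $e$ and send $e$ to $\pm(\cos\theta\,e+\sin\theta\,\nu)$. For $u \in T_xM_t$, we have $\langle \mu w,O_\pm u \rangle=\langle \nu,O_\pm u \rangle=\pm\sin\theta\langle e,u \rangle$. Hence
\begin{gather*}
\langle A'e_i-\mu\xi_iw,O_\pm u \rangle=\langle A'e_i,u \rangle-\langle v_\pm,e_i \rangle\langle e,u \rangle, \\
v_\pm := (1\mp\cos\theta)A'e\pm\sin\theta\,\xi.
\end{gather*}
Fix one of the signs. Put $\tilde{B}=O_\pm^*BO_\pm$, $Y=\tilde{B}-A$, and $N=-(\tilde{B}+\tau I)^{-1}Y$. With $P=O_\pm(I+N)$, inequality \eqref{fine} becomes
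\begin{align*}
c_2d &\leq \mathcal{D}(A,\tilde{B})+2\tr(aYN)+\tr\big(aN^*(\tilde{B}+\mu I)N\big) \\
&\quad +2\langle Nav_\pm,e \rangle+2\langle a(v_\pm-\zeta\sin\theta\,\xi),e \rangle-\frac{c_1}{2}\mu|w|^2|\xi|^2.
\end{align*}
The first three terms on the right add up to
\[\mathcal{D}(A,\tilde{B})-\dot\gamma(A)[Y(\tilde{B}+\tau I)^{-1}Y]-(\tau-\mu)\tr(aN^*N).\]
By Lemma \ref{shift}, this is at most $-\frac{\tau}{2}\tr(aN^*N)$. Young's inequality now gives
\begin{equation} \label{each.sign}
c_2d \leq C|v_\pm|^2+2\langle a(v_\pm-\zeta\sin\theta\,\xi),e \rangle-\frac{c_1}{2}\mu|w|^2|\xi|^2.
\end{equation}

\textit{Step 4: Averaging.} We average the two inequalities \eqref{each.sign} with the weights $p_\pm=\frac12(1\pm\cos\theta)$. By \eqref{first.order},
\begin{align*}
p_+v_++p_-v_- &= \sin^2\theta\,A'e+\sin\theta\cos\theta\,\xi=\sin\theta\,\xi+O(\delta), \\
p_+|v_+|^2+p_-|v_-|^2 &= \sin^2\theta\,(|A'e|^2+|\xi|^2) \leq C(1-\cos\theta)|\xi|^2+C\delta^2.
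\end{align*}
Since $1-\zeta=O(\delta)$, we conclude that
\[c_2d \leq C\mu d+\Big( C-\frac{c_1\zeta}{\mu} \Big)(1-\cos\theta)|\xi|^2.\]
As $\mu \leq C\varepsilon$ and $d>0$, this is impossible if $\varepsilon_0$ is small. \\

\begin{theorem} \label{depth}
For each $\varepsilon \leq \varepsilon_0$, we have $GD \to 0$ along every sequence of points at which $G \to \infty$.
\end{theorem}

\textbf{Proof.}
Suppose that $GD$ is bounded away from zero along such a sequence. Consider the blow-up sequence centered at these points, normalized by $G(0,0)=1$. After passing to a subsequence, the limit
\[\Theta(R)=\lim_{j \to \infty} \sup_{\{\omega \leq R\}} Q\]
exists for every positive integer $R$. It increases to a finite limit $\Theta(\infty)$.

Fix $R$, and let $z_{R,j}$ be a maximum point of $D\mu^{-1-\sigma}(R^2+\omega)^{-2}$ on the $j$-th flow. Evaluating at $(0,0)$ shows that the maximum is bounded from below independently of $j$. On the other hand,
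\[D\mu^{-1-\sigma} \leq CG^{-2-\sigma} \leq C\omega^{1+\sigma/2}.\]
Hence $\omega$, $G$, and $1/D$ are all bounded at $z_{R,j}$ by an integer $C(R)$ which is independent of $j$. In particular, $z_{R,j}$ does not lie at the initial time if $j$ is large. After a further dilation by a bounded factor, we may apply Lemma \ref{two.point} with $\phi=2\log(R^2+\omega)+\text{const}$. By \eqref{omega}, $|\nabla\phi|^2+|\Box\phi| \leq C/(R^2+\omega)$. For large $j$, it follows that
\begin{equation} \label{type.one}
R^2+\omega \leq CG^{-2} \leq C\omega \qquad \text{at } z_{R,j},
\end{equation}
where $C$ is independent of $R$.

For each $R$, we choose $j=j(R) \ge R$ so large that \eqref{type.one} holds, that $r_j^2C(R) \leq 1/R$, that $Q \leq \Theta(\infty)+1/R$ on $\{\omega \leq RC(R)\}$, and that there is a point $z_R'$ with $\omega(z_R') \leq R$ and $Q(z_R') \geq \Theta(R)-1/R$. Write $z_R=z_{R,j(R)}$, and dilate the $j(R)$-th flow about $(0,0)$ so that $\omega(z_R)=1$. This gives a new blow-up sequence, indexed by $R$. By \eqref{type.one}, we have $1 \leq G(z_R) \leq C$ and $\omega(z_R') \to 0$. Moreover, the points $z_R'$ are maximal. By Proposition \ref{blowdown}, a subsequence converges on $(-\infty,0)$ to a cylinder which collapses at time $0$.

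We may assume that the times of the points $z_R$ converge to some $t_* \in [-1,0]$. By Proposition \ref{inscribed}, the domain at the time of $z_R$ contains a ball of radius $\alpha/C$ within a bounded distance from the origin, and so do all earlier domains. Since the cylinder collapses at time $0$, this rules out $t_*=0$. Thus $t_*<0$, and at the time of $z_R$ the domains converge smoothly to a convex solid cylinder. The set of points $y$ with $Z>0$ is an exterior tangent ball in normal coordinates, and its radius is bounded from above and below. It is therefore disjoint from the closed domain when $R$ is large. This means that $D(z_R)=0$, contrary to the construction of $z_R$. \\

\textbf{Proof of statements (iii)--(v).}
Consider a sequence of points at which $G \to \infty$, and rescale so that $G(0,0)=1$ and $\nu(0,0)=e_{n+1}$. Theorem \ref{depth} holds for every small $\varepsilon$. Hence each limit of points of $\overline{\Omega}_0$ lies in the half-space $\{y_{n+1} \leq 0\}$. A subsequence of the sheets through the origin converges smoothly, so $\liminf \lambda_1(0,0) \geq 0$. This proves (iii).

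Suppose that $\Omega_0$ meets the exterior tangent ball of a fixed radius $1/\delta$ for infinitely many $j$. The points of intersection then converge to the origin. By (iii), the sheet through the origin does not enter this ball near the origin. The nearby points on its outer side were swept out at earlier times, so they do not belong to $\Omega_0$. This contradiction, together with Proposition \ref{inscribed}, proves (v).

Finally, suppose that $G \to \infty$ and $\limsup \lambda_{k-1}/G \leq 0$ along a sequence of points. By (iii), each limit $A$ of the matrices $h/G$ satisfies $\lambda_1=\dots=\lambda_{k-1}=0$. By Corollary \ref{cylindrical}, $\tr A \leq q_{k-1}\gamma(A)$, and therefore $A$ is a multiple of $E_{k-1}$ in a suitable basis. This proves (iv). \\

\section{Immersed hypersurfaces} \label{sec.immersed}

\begin{definition}
Let $M$ be a closed hypersurface immersed in $X$, with unit normal $\nu$. A \emph{collar of depth $s$} consists of a Riemannian manifold $W$ with $\partial W=M$ and a local isometry $\pi:W \to X$ which extends the immersion and maps the outward normal to $\nu$. We require that $d=\dist(\cdot,M)$ is less than $s$ on $W$, and that the sets $\{d \leq s'\}$ are compact for all $s'<s$.
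\end{definition}

\begin{proposition} \label{collar}
(a) For each $b>0$ there is $s_0=s_0(b,X)>0$ such that every closed immersed hypersurface with $\lambda_1+\dots+\lambda_{n-1} \geq b$ has a collar of depth $s_0$. \\
(b) If $X$ satisfies \eqref{ambient}, then every closed, immersed, $\kappa$-$k$-convex hypersurface has a collar of depth $s_0$ for every $s_0>0$.
\end{proposition}

\textbf{Proof.}
The normal exponential map gives a collar of some small depth $s_1$. Suppose that it has been extended to a collar $W$ of depth $s \in [s_1,s_0]$. We will increase the depth by an amount which depends only on $M$, $X$, $s_0$, and $s_1$. All constants below depend only on these data.

\textit{Step 1: Barriers.} Let $z \in W$ with $\ell=d(z) \geq s_1/2$, and let $c:[0,\ell] \to W$ be a shortest geodesic from $M$ to $z$. Put $\phi \equiv 1$ in case (a), and $\phi(\tau)=e^{\kappa(\ell-\tau)}$ in case (b). Using Fermi coordinates along $\pi \circ c$, we choose a smooth family of paths in $X$ from $M$ to the points $p$ of a ball $B_r(\pi z)$ of uniform radius. We arrange that the normal variation fields are $\phi$ times parallel fields. Let $u_z(p)$ be the length of the path which ends at $p$. Then $u_z$ is uniformly bounded in $C^3$. At $\pi z$, we have $u_z=\ell$, $|\overline{\nabla}u_z|=1$, and
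\[\overline{\nabla}^2u_z(e,e)=-\phi(0)^2h(e,e)+\int_0^\ell \big( \phi'^2-\phi^2\,\overline{R}(e,\dot{c},e,\dot{c}) \big)\,d\tau\]
for each parallel unit field $e \perp \dot{c}$. In case (a), the trace of this form over an $(n-1)$-plane is at most $-b+C(X)s_0$. We choose $s_0$ so that this is at most $-b/2$. In case (b), its trace over a $k$-plane is at most $-\phi(0)^2(\lambda_1+\dots+\lambda_k-k\kappa)-k\kappa$. Thus, in both cases,
\begin{equation} \label{trace}
\tr_P \overline{\nabla}^2u_z \leq -c<0 \quad \text{at } \pi z, \text{ for each $(n-1)$-plane } P \perp \overline{\nabla}u_z.
\end{equation}

Let $N_z=\{p \in B_r(\pi z):u_z(p)<s\}$. For $p \in N_z$, the chosen path lifts to $W$. Indeed, the lift stays within distance $Cr$ of $c$, except possibly on a final piece of length $Cr$. If $r$ is small, it therefore does not return to $\partial W$. As its length is less than $s$, it stays in a compact set. The endpoints of the lifts define a continuous section $\chi_z:N_z \to W$ of $\pi$ with $\chi_z(\pi z)=z$.

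\textit{Step 2: Intersections of barriers.} We claim the following, uniformly in $o \in X$.
\begin{itemize}
\item[(A)] For each $r_1>0$ there is $\rho>0$ such that $N_{z_1} \cap N_{z_2} \cap N_{z_3}$ meets $B_{r_1}(o)$ whenever $\pi z_1,\pi z_2,\pi z_3 \in B_\rho(o)$.
\item[(B)] There is $r_1>0$ such that $N_{z_1} \cap N_{z_2} \cap B_{r_1}(o)$ lies in one component of $N_{z_1} \cap N_{z_2}$ whenever $\pi z_1,\pi z_2 \in B_{r_1}(o)$.
\end{itemize}
If either claim fails, there is a sequence of counterexamples with $d(\pi z_i,o) \to 0$. In normal coordinates at $o$, the functions $u_{z_i}-s$ converge in $C^2$, along a subsequence, to functions $u_i$. These satisfy $u_i(0) \leq 0$, have unit gradients $v_i$ at the origin, and satisfy \eqref{trace} there.

For (A), it suffices to find points arbitrarily close to the origin at which all three functions $u_i$ are negative. If $0$ is not in the convex hull of the $v_i$, there is a common direction of decrease. Otherwise, we will find a vector $e$ orthogonal to all $v_i$, and a vector $e'$, such that
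\begin{equation} \label{descent}
\langle v_i,e' \rangle+\tfrac12D^2u_i(e,e)<0 \qquad (i=1,2,3).
\end{equation}
The points $\tau e+\tau^2e'$ with $\tau>0$ small then have the required property. Suppose first that the $v_i$ span a plane. Up to scaling, they satisfy just one linear relation $\sum\theta_iv_i=0$, where $\theta_i \geq 0$ and $\sum\theta_i=1$. By \eqref{trace}, there is a vector $e$ orthogonal to this plane with $\sum\theta_iD^2u_i(e,e)<0$. We can choose $e'$ so that the three expressions in \eqref{descent} are equal, and then they are negative. In the remaining case, we may assume $v_1=v_2=-v_3$. The forms $D^2(u_1+u_3)$ and $D^2(u_2+u_3)$ have negative trace on $v_1^\perp$. Choose an orthonormal basis of $v_1^\perp$ in which the first form has constant diagonal. Then both forms are negative on one of the basis vectors $e$, and \eqref{descent} holds for a suitable multiple $e'$ of $v_1$. This proves (A).

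For (B), suppose first that there is a direction $e$ in which every $u_i$ with $u_i(0)=0$ strictly decreases. Fix a small $\tau>0$. Far out in the sequence, each point of $N_{z_1} \cap N_{z_2}$ near the origin can be moved by $\tau e$ within this set. It arrives in a fixed ball about $\tau e$ which is contained in the set. This proves (B) in this case. Otherwise $u_1(0)=u_2(0)=0$ and, say, $v_1=-v_2=e_{n+1}$. Near the origin, $N_{z_1} \cap N_{z_2}$ then has the form $\{\varphi_2(y')<y_{n+1}<\varphi_1(y')\}$. The functions $\psi=\varphi_1-\varphi_2$ converge in $C^2$ to a function which vanishes to first order at the origin and has Hessian $-D^2(u_1+u_2)$ there. By \eqref{trace}, this Hessian is positive definite on some two-plane $P$. Far out in the sequence, $\psi$ is therefore convex along the planes parallel to $P$ near the origin, and positive on a fixed connected neighborhood of a small circle in $P$. From each point sufficiently near the origin there is a ray parallel to $P$ along which $\psi$ does not decrease until the ray reaches this neighborhood. This proves (B).

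\textit{Step 3: Local injectivity.} We claim that there are $0<\delta<\rho$ such that, for all $z,z' \in W$ with $d_W(z,z')<3\rho$,
\begin{equation} \label{gap}
\pi z=\pi z' \ \Longrightarrow\ z=z', \qquad\quad d_X(\pi z,\pi z')<2\delta \ \Longrightarrow\ d_W(z,z')<\rho.
\end{equation}
This is clear when $d(z) \leq \frac34s_1$. Otherwise, put $o=\pi z$ and let $r_1$ be as in (B). We choose $\rho$ so that $3\rho<\min\{r_1,s_1/4\}$ and (A) holds on $B_{3\rho}(o)$. Call $z_1,z_2 \in B_{3\rho}(z)$ equivalent if $\chi_{z_1}=\chi_{z_2}$ on $N_{z_1} \cap N_{z_2} \cap B_{r_1}(o)$. By (B), it suffices that they agree at one point of this set. By (A), the relation is therefore transitive. Its classes are open and $B_{3\rho}(z)$ is connected, so $z'$ is equivalent to $z$.

If $\pi z=\pi z'$, then $z=\chi_z(o)=\chi_{z'}(o)=z'$. Next, given a small $r_2>0$, we can use (A) to choose $\delta$ so that $N_z \cap N_{z'}$ contains a point $p \in B_{r_2}(o)$ whenever $d_X(\pi z,\pi z')<2\delta$. Moving along the negative gradients of $u_z$ and $u_{z'}$, we can join $p$ to $\pi z$ within $N_z$, and to $\pi z'$ within $N_{z'}$, by paths of length at most $C(r_2+\delta)$. Since $\chi_z(p)=\chi_{z'}(p)$, we obtain $d_W(z,z')<\rho$ if $r_2$ and $\delta$ are small. This proves \eqref{gap}.

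\textit{Step 4: Gluing.} Take the disjoint union of the balls $B_\delta(\pi z)$, $z \in W$. Glue the balls indexed by $z$ and $z'$ along their whole intersection in $X$ if $d_W(z,z')<\rho$. By \eqref{gap}, this defines an equivalence relation. Two balls are glued either along their whole intersection or not at all, so the quotient $\hat{W}$ is a Hausdorff manifold with a local isometry to $X$. By \eqref{gap}, the map which sends $z$ to the center of its ball embeds $W$ into $\hat{W}$. We delete the thin outer collar which has been added along $M$.

A path of length less than $s$ which starts on $M$ stays in $W$. Moreover, the closed ball of radius $\frac34\delta$ about any point of $W$ is compact in $\hat{W}$. Hence $\{\dist(\cdot,M)<s+\delta/2\} \subset \hat{W}$ is a collar of depth $s+\delta/2$. After finitely many steps, we reach the depth $s_0$. \\

\textbf{Proof of Theorems \ref{main} and \ref{general}.}
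We have proved Theorem \ref{general} for embedded solutions. It remains to prove (ii)--(iv) for immersed solutions. By \eqref{pinching} and (S1), there is $b>0$ such that $\lambda_1+\dots+\lambda_{n-1} \geq b$ for all $t$. Let $s_0$ be as in Proposition \ref{collar}(a); we may assume that $s_0$ is less than the injectivity radius of $X$. Choose $t_1<T$ with $T-t_1 \leq cs_0^2$, where $c$ is small, and let $W$ be a collar of depth $s_0$ for $M_{t_1}$. For $t$ slightly larger than $t_1$, the flow lifts to a family of embedded hypersurfaces in $W$, which bound decreasing domains. We claim that this continues up to time $T$, and that the lifted flow stays in $\{d<s_0/4\}$.

Let $d(z)=s_0/4$. While the distance from $z$ to the lifted hypersurface lies between $s_0/16$ and $s_0/8$, comparison with a geodesic sphere gives $G \leq CH \leq C/s_0$ at each nearest point. If $c$ is small, the flow therefore cannot reach $z$.

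Suppose next that there is a first time of self-contact. Shortly before that time, each local piece of the hypersurface through the point of contact sweeps out a one-sided neighborhood of that point on its outer side. These swept regions are disjoint. Hence there are exactly two pieces, and they touch from the inside with opposite normals. This contradicts $H>0$, and the claim follows.

We now choose a compact smooth domain which contains $\{d \leq s_0/2\}$ and a thin outer collar of $M_{t_1}$ in its interior. We change the metric to a product near its boundary and form the double. The lifted flow and its mirror image form an embedded flow of boundaries in a closed manifold, and this flow satisfies \eqref{pinching}. Hence (ii)--(iv) hold on $[t_1,T)$. On $[0,t_1]$ they hold by compactness. This proves Theorem \ref{general}. In view of Proposition \ref{harmonic}, Theorem \ref{main} follows. \\

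Corollary \ref{sigma} follows from Theorem \ref{general} and Proposition \ref{roots}, since a closed solution in $\R^{n+1}$ stays in a bounded region and may be placed in a large flat torus. \\

\textbf{Proof of Theorem \ref{filling}.}
By Proposition \ref{collar}(b), $M_0$ has collars of every depth. Consider a shortest geodesic of length $\ell$ from $M_0$ to a point of a collar. The second variation formula with $\phi(\tau)=\sinh(\kappa(\ell-\tau))$ gives $\lambda_1+\dots+\lambda_k \leq k\kappa\coth(\kappa\ell)$ at its initial point. For $\kappa=0$, the choice $\phi(\tau)=\ell-\tau$ gives the bound $k/\ell$. Thus $\ell$ is bounded in terms of $M_0$, and a sufficiently deep collar $W$ is compact.

If $k=2$, we regard $W$ as a domain in a closed manifold and apply Theorem 1.2 and Corollary 1.3 of \cite{BH}. These state that a compact domain which satisfies \eqref{ambient} with $k=2$ and has $\kappa$-two-convex boundary admits a flow with surgery that becomes extinct in finite time, and that its components are $1$-handlebodies. Projecting this flow to $X$ completes the proof. \\

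\appendix

\section{Estimates from regularity theory}

We record the standard results used in Section \ref{sec.derivative}. The first consists of the estimates of Krylov and Safonov; see \cite{Lieberman}, Chapter VII. Part (c) follows from their H\"older estimate by scaling.

\begin{theorem} \label{KS}
Let $\Box=\partial_t-a^{ij}\partial_i\partial_j$ have measurable coefficients with $K^{-1}I \leq a \leq KI$, and let $u$ be smooth on $\R^n \times (-\infty,0]$. There are $p,C>0$, depending only on $n$ and $K$, with the following properties. \\
(a) If $u \geq 0$ and $\Box u \geq 0$, then $\|u\|_{L^p(B_2 \times [-3,-\frac12])} \leq Cu(0,0)$. \\
(b) If $u \geq 0$ and $\Box u \leq 0$, then $\sup_{B_1 \times [-2,-\frac12]}u \leq C\|u\|_{L^p(B_2 \times [-3,-\frac12])}$. \\
(c) If $u$ is bounded and $\Box u=0$, then $u$ is constant.
\end{theorem}

\begin{theorem} \label{EK}
Let $\gamma$ satisfy (S1) and (S2). Suppose that $u \in C^\infty(\R^n)$ solves $\gamma(D^2u)=1$, and that $D^2u$ takes values in a compact subset of $\Gamma$. Then $D^2u$ is constant.
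\end{theorem}

\textbf{Proof.}
The infimum of the tangent planes of $\gamma$ over the given compact set is a concave, uniformly elliptic operator on all symmetric matrices, and it agrees with $\gamma$ on that set. The Evans-Krylov theorem (\cite{CC}, Chapter 6) gives $[D^2u]_{C^{\alpha}(B_R)} \leq CR^{-\alpha}\sup|D^2u|$ for some $\alpha>0$. Let $R \to \infty$. \\

\end{document}
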